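\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\tO}{\widetilde O}
\newcommand{\step}[1]{\medskip\emph{Step }#1.\ \:}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title[Primality testing in nearly cubic time]
  {Jacobi sums and primality testing in nearly cubic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

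\begin{document}
\baselineskip 16pt

\begin{abstract}
Lenstra and Pomerance raised the continuous postage stamp problem while
proving that the primality of an integer $n$ can be decided deterministically
in $(\log n)^{6+o(1)}$ bit operations. We show that
  $$ O\big((\log n)^{3.3+\eps}\big) $$
bit operations suffice. The proof assumes no form of the Riemann hypothesis,
and the results on primes that it uses are classical. The Poisson--Dirichlet
law for shifted primes, established in a recent preprint, improves the bound
to
  $$ O\big((\log n)^{3+\eps}\big). $$
The law enters the estimate of the running time only, and not the proof of
correctness.

The test checks the Frobenius congruence for Jacobi sums in a collection of
cyclic fields. Its analysis rests on the fact that a few Jacobi sums generate
a very large group modulo any large prime.
\end{abstract}

\maketitle

\section{Background: postage stamps and primality}

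In \cite{L09}, Lev estimates the Frobenius number of an open subset of
$(0,1)$ in terms of its measure. The problem goes back to Lenstra and
Pomerance \cite{LP19}, who needed its logarithmic version for a definite
purpose: to build a ring of prescribed degree out of Gaussian periods, and so
to speed up the primality test of Agrawal, Kayal, and Saxena. We take up the
question behind that work. How fast can one decide, deterministically and
provably, whether an integer $n$ is prime?

Throughout, $L$ is the number of binary digits of $n$. Miller \cite{M76} gave
a test taking time $L^{4+o(1)}$, whose correctness depends on the generalized
Riemann hypothesis (GRH). Without this hypothesis, the Jacobi sum test of
\cite{APR83,CL84} takes time $L^{O(\log\log L)}$, the test of \cite{AKS04}
takes time $L^{7.5+o(1)}$, and that of \cite{LP19} takes time $L^{6+o(1)}$.
If random choices are allowed, a proof of primality can be found in expected
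time $L^{4+o(1)}$; see \cite{B07}.

Two recent preprints obtain deterministic bounds from strong information on
the zeros of $L$-functions. Shunia \cite{S26} reaches $L^{4+o(1)}$ by
appealing to a newly announced proof of the extended Riemann hypothesis (a
suitable zero-free half-plane would do). In \cite{X26}, nearly cubic time is
reached under GRH. For deterministic tests that need no such information, the
best exponent we know of in the literature is $6$.

\section{Preliminaries: an example and summary of results}\label{s:prelim}

Let $f$ be an odd prime and $\zeta:=e^{2\pi i/f}$. For $f\nmid b$, let
$\sigma_b$ denote the automorphism $\zeta\mapsto\zeta^b$ of $\Q(\zeta)$, and
also its restriction to any subfield. The action of group rings on
multiplicative groups is written exponentially. We write $N$ for the absolute
norm, $\omega(m)$ for the number of distinct prime factors of $m$, and $P(m)$
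for the largest of them.

If $n\ne f$ is prime, then $\gamma^n\equiv\sigma_n\gamma\pmod n$ for every
$\gamma\in\Z[\zeta]$. The elements on which we test this congruence are those
of the following classical example.

\begin{example}\label{x:jacobi}
Let $\ell=mf+1$ be a prime, let $z$ have order $f$ modulo $\ell$, and put
$\fL:=(\ell,\zeta-z)$. Define a character $\chi$ of order $f$ modulo $\ell$
by $\chi(a)\equiv a^m\pmod\fL$, and consider the Jacobi sum
  $$ J:=\sum_{a=2}^{\ell-1}\chi(a(1-a)); $$
it is well known that $J\overline J=\ell$. Let $1\le b\le f-1$. Expanding
$a^{bm}(1-a)^{bm}$, summing over $a$, and noting that $m$ is even, we get
\begin{equation}\label{e:binom}
  \sigma_bJ\equiv-\binom{bm}{(f-b)m}\pmod\fL.
\end{equation}
The right-hand side vanishes for $b<f/2$, and a comparison of norms gives
Stickelberger's relation
  $$ (J)=\fL^\theta,\qquad \theta:=\sum_{0<b<f/2}\sigma_b^{-1}. $$
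For a subfield $K\subseteq\Q(\zeta)$, let $\gamma_\ell\in\cO_K$ be the
relative norm of $J$. The prime $\ell$ splits completely in $K$, and
\begin{equation}\label{e:stick}
  (\gamma_\ell)=\fl^\theta,\qquad \fl:=\fL\cap\cO_K.
\end{equation}
\end{example}

We say that $n$ \emph{passes the test} $(K,\ell)$ if $\gcd(n,2f\ell)=1$ and
\begin{equation}\label{e:test}
  \gamma_\ell^{\,n}\equiv\sigma_n\gamma_\ell\pmod{n\cO_K}.
\end{equation}
A suitable collection of such tests turns out to recognize the primes. Time
is measured in bit operations on a random access machine.

\begin{maintheorem}
Let $\eps>0$.
\begin{itemize}
\item[(i)] There is a deterministic algorithm which decides whether $n$ is
  prime in time $O(L^{3.3+\eps})$.
\item[(ii)] There is a deterministic algorithm which decides whether $n$ is
  prime and which, given the Poisson--Dirichlet law of \cite{O26}
  (Theorem~\ref{t:PD} below), runs in time $O(L^{3+\eps})$.
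\end{itemize}
\end{maintheorem}

We separate the two parts because \cite{O26} is a preprint, which we use as a
black box. Part (i), and the correctness of both algorithms, depend on
long-established results only. Already part (i) improves on the exponent $4$
of \cite{M76,B07,S26}. Part (ii) does not improve on the exponent of
\cite{X26}; it attains that exponent without assuming GRH.

Here is the idea. Let $p$ be a prime divisor of $n$, and let $\psi$ be a
Dirichlet character defining $K$. If $n$ passes enough tests $(K,\ell)$, then
the algebraic integers $n-\psi(n)$ and $p-\psi(p)$ have a large common
divisor (Theorem~\ref{t:lower}). Unless $n$ is a power of $p$, this can hold
only for a family of characters whose orders have a small sum
(Theorem~\ref{t:upper}). Thus the degrees of our fields are added, whereas in
\cite{LP19} they are multiplied, and no postage stamp problem has to be
solved.

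Several ingredients are borrowed. Frobenius congruences in Galois extensions
are the subject of \cite{Le85}, and they are also used in \cite{X26}. We have
not compared our argument with that of \cite{X26} in detail, and some of our
auxiliary results may have counterparts there. Playing a lower bound for the
size of a group against a box principle for the numbers $n^ip^j$ is the
method of \cite{AKS04}. Lower bounds obtained by counting smooth numbers
appear in \cite{KP97}. Applying the box principle to products of split primes
in a class group is in the spirit of \cite{EV07}, and the same way of
producing many numbers of absolute value $1$ underlies OpenAI's recent
counterexample to the unit distance conjecture. The squaring argument in
Theorem~\ref{t:upper} is that of Beukers and Smyth \cite{BS02}.

In Section~\ref{s:small} we dispose of the integers all of whose prime
divisors are small. Section~\ref{s:aux} contains the facts about primes that
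we need. Section~\ref{s:more} proves the two theorems just mentioned and
estimates the cost of one test. The proof is completed in
Section~\ref{s:large}.

\section{Proof of the Main Theorem: small prime divisors}\label{s:small}

Let $n$ be odd and write $n-1=2^ej$ with $j$ odd. Recall that $n$ is a
\emph{strong probable prime} to the base $a$ if $a^j\equiv1\pmod n$, or
$a^{2^ij}\equiv-1\pmod n$ for some $0\le i<e$. This holds whenever $n$ is a
prime not dividing $a$. It implies that $a^{n-1}\equiv1\pmod n$, and that the
power of $2$ in the order of $a$ modulo $p$ is the same for all primes
$p\mid n$.

The next lemma combines Miller's analysis of this condition with Linnik's use
of the large sieve.

\begin{lemma}\label{l:small}
If $n$ is odd, sufficiently large, and a strong probable prime to every base
$2\le a\le L$, then $n$ has a prime divisor $p$ with
$\log p\ge(\log L)^{1.9}$.
\end{lemma}

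\begin{proof}
All prime divisors of $n$ exceed $L$. Suppose that all of them are less than
$y:=\exp((\log L)^{1.9})$. Let $\Psi(X)$ count the positive integers up to
$X$ having no prime factor greater than $L$. By \cite[Theorem 2.1]{KP97} we
have $\Psi(X)\ge X^{1-\log\log X/\log L}$ for $X\ge L\ge4$, whence
\begin{equation}\label{e:smooth}
  X/\Psi(X)\le L^{o(1)}\qquad(L\le X\le y^4).
\end{equation}

If $p^2\mid n$, then the congruence $a^{n-1}\equiv1\pmod{p^2}$ has at most
$p-1$ solutions and at least $\Psi(p^2)$ solutions, contrary to
\eqref{e:smooth}. So $n$ is squarefree, and $\omega(n)\gg L/(\log L)^{1.9}$.

Choose a prime $p_0\mid n$ for which the power of $2$ in $p_0-1$ is smallest.
For any other prime $p\mid n$, consider the character
$\big(\frac\cdot{pp_0}\big)$ if the powers of $2$ in $p-1$ and $p_0-1$ agree,
and the character $\big(\frac\cdot p\big)$ otherwise. A unit modulo $p$ is a
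non-residue exactly when its order contains the full power of $2$ in $p-1$.
Therefore each of these $\omega(n)-1$ distinct primitive characters equals
$1$ on all positive integers up to $L$, and so on all integers counted by
$\Psi(y^4)$. Their conductors are at most $y^2$. The large sieve inequality
\cite[Theorem 7.13]{IK04} now gives
  $$ (\omega(n)-1)\Psi(y^4)^2\le 2y^4\,\Psi(y^4), $$
which contradicts \eqref{e:smooth}.
\end{proof}

\section{Auxiliary results}\label{s:aux}

We need primes $f$ for which $f-1$ factors conveniently, and primes
$\ell\equiv1\pmod f$ which are not too large.

\begin{theorem}[Friedlander \cite{F89}]\label{t:fried}
For any fixed $\beta>1/(2\sqrt e)$, and in particular for $\beta=1/3$, there
are $\gg x/\log x$ primes $f\le x$ with $P(f-1)\le x^\beta$, provided that
$x$ is large.
\end{theorem}

\begin{theorem}[Alford--Granville--Pomerance,
  a special case of {\cite[Theorem 2.1]{AGP94}}]\label{t:AGP}
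Fix $0<B<5/12$. If $y$ is large, then for all but $O_B(1)$ primes $f\le y^B$
there are at least $\pi(y)/(2f)$ primes $\ell\le y$ with
$\ell\equiv1\pmod f$.
\end{theorem}

The following theorem is used only in part (ii) of the Main Theorem.

\begin{theorem}[OpenAI {\cite[Theorem 1.1]{O26}}]\label{t:PD}
Let $f$ be a uniformly random prime in $[3,x]$. Let $q_1\ge q_2\ge\dotsb$ be
the prime factors of $f-1$, listed with multiplicity and followed by ones.
For each fixed $r$, as $x\to\infty$, the vector
$(\log q_i/\log(f-1))_{i\le r}$ converges in distribution to the first $r$
coordinates of the Poisson--Dirichlet law with parameter $1$.
\end{theorem}

The limit law has positive density in the region $u_1>\dots>u_r>0$,
$u_1+\dots+u_r<1$. Considering the open set
$1/r>u_1>\dots>u_r>1/r-\eta/2$ and discarding the primes $f\le x/\log x$, we
obtain the only consequence that we need.

\begin{corollary}\label{c:PD}
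Fix an integer $r\ge2$ and $0<\eta<1/r$. For large $x$ there are
$\gg x/\log x$ primes $f\le x$ such that $f-1$ is divisible by a product of
$r$ primes from $[x^{1/r-\eta},x^{1/r}]$.
\end{corollary}

Call a prime $f\le L^3$ \emph{admissible} if $f\nmid 2n$, if
$2^{\omega(f-1)}\le(\log L)^{0.8}$, and if the largest power of $2$ dividing
$f-1$ is at most $(\log L)^4$. For such $f$, let $t(f)$ be the product of
those odd primes $r\mid f-1$ for which $n$ is not an $r$th power modulo $f$.

\begin{lemma}\label{l:adm}
Fix $\eps>0$ and let $L^{1+\eps}\le x\le L^3$. As $n\to\infty$, all but
$o(x/\log x)$ primes $f\le x$ are admissible and satisfy
  $$ f>x/\log x,\qquad t(f)\ge\sqrt{x/L}\,/(\log L)^6. $$
\end{lemma}

\begin{proof}
At most $L+1$ primes divide $2n$, and $O(x/\log^2x)$ primes are at most
$x/\log x$. By a theorem of Erd\H os \cite{E35}, all but $o(x/\log x)$ primes
$f\le x$ have $\omega(f-1)\le1.1\log\log x$; note that $1.1\log2<0.8$. Only
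$O(x/\log^2L)$ integers up to $x$ have squarefull part greater than
$(\log L)^4$, and we discard $f$ if $f-1$ is among them.

Put $j_0:=\sqrt{x/L}/\log L$. The primes modulo which $n$ has order at most
$j_0$ divide $\prod_{j\le j_0}(n^j-1)$, so there are
$O(j_0^2L)=O(x/\log^2L)$ of them. Finally, an odd prime which divides $f-1$
exactly once and divides the order of $n$ modulo $f$ also divides $t(f)$. For
the remaining primes $f$ we thus have $j_0<2(\log L)^4\,t(f)$.
\end{proof}

We also recall that for an odd character $\psi$ modulo $f$,
\begin{equation}\label{e:nonzero}
  \sum_{0<b<f/2}\psi(b)
    =\frac{\overline\psi(2)-2}f\sum_{b=1}^{f-1}b\,\psi(b)\ne0,
\end{equation}
since the last sum is a non-zero multiple of $L(1,\overline\psi)$; see
\cite[Chapter 4]{W97}.

\section{More auxiliary results}\label{s:more}

Our first theorem is the heart of the matter. Jacobi sums are themselves too
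large for a direct count of their products modulo $p$. We count elements of
much smaller height instead, and carry them into the group generated by the
Jacobi sums by means of $\theta$. What is lost in this passage does not
depend on the number of Jacobi sums.

\begin{theorem}\label{t:lower}
Let $\psi$ be an odd character of order $D$ modulo a prime $f$, let $K$ be
the subfield of $\Q(\zeta)$ of degree $D$, and write $\nu:=2^{\omega(D)}$.
Suppose that $n$ passes the tests $(K,\ell_1),\dots,(K,\ell_k)$, where the
primes $\ell_j\equiv1\pmod f$ are distinct and do not exceed $Y$. Let $p$ be
a prime divisor of $n$, and $\kappa$ a positive integer with
$\nu\kappa\le k$ and $2Y^{\nu\kappa}<p$. Then the ideal
$\fd:=(n-\psi(n),\,p-\psi(p))$ of the ring $R:=\Z[e^{2\pi i/D}]$ satisfies
  $$ (N\fd)^{1/D}\ge\frac1{2f^2}\Big(\frac k{\nu\kappa}\Big)^\kappa. $$
\end{theorem}

\begin{proof}
Let $\sigma$ generate the Galois group $\Gamma$ of $K$. Since $\psi$ is odd,
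$D$ is even and $\sigma^{D/2}$ is complex conjugation. The rule
$\sigma_b\mapsto\psi(b)$ identifies $\Z[\Gamma]/(\Phi_D(\sigma))$ with $R$,
where $\Phi_D$ is the cyclotomic polynomial. Put
  $$ \Pi:=\prod_{r\mid D,\ r\text{ prime}}(1-\sigma^{D/r}). $$
Then $\Pi\,\Phi_D(\sigma)=0$ and $\psi(\Pi)\ne0$. Because of the factor with
$r=2$, all conjugates of $\alpha^\Pi$ have absolute value $1$, for any
$\alpha\in K^\times$.

Let $\fl_j$ be the prime above $\ell_j$ appearing in \eqref{e:stick}. Let $U$
be the group of all $\alpha^\Pi$, where $(\alpha)=\prod_j\fl_j^{e_j}$ with
$e_j\in\Z[\Gamma]$. The image $\overline U$ of $U$ in $(\cO_K/p)^\times$ is
an $R$-module. We estimate its size from above and from below.

\step1 For $\alpha$ as above, \eqref{e:stick} shows that
$\alpha^\theta=\xi\prod_j\gamma_{\ell_j}^{e_j}$ with a unit $\xi$. Hence
  $$ (\alpha^\Pi)^\theta=\xi^\Pi\prod_j\gamma_{\ell_j}^{e_j\Pi}. $$
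By Kronecker's theorem $\xi^\Pi$ is a root of unity. It is thus of the form
$\pm\zeta^i$, and is annihilated by $n-\sigma_n$ as $n$ is odd. By
\eqref{e:test}, the other factors are annihilated by $n-\sigma_n$ modulo $p$.
Also, $p-\sigma_p$ annihilates the whole group $(\cO_K/p)^\times$. Therefore
$\overline U$ is annihilated by the ideal $\psi(\theta)\fd$, which is
non-zero by \eqref{e:nonzero}.

As $p$ is unramified, $(\cO_K/p)^\times$ is the product of the multiplicative
groups of the residue fields above $p$. These groups are cyclic, and $\Gamma$
permutes them transitively. So the character group of $(\cO_K/p)^\times$ is
generated, as a $\Z[\Gamma]$-module, by a faithful character of one factor.
Its quotient, the character group of $\overline U$, is then a cyclic
$R$-module annihilated by $\psi(\theta)\fd$. All conjugates of $\psi(\theta)$
are less than $f$ in absolute value, and we conclude that
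\begin{equation}\label{e:Uupper}
  |\overline U|\le N(\psi(\theta)\fd)\le f^D\,N\fd.
\end{equation}

\step2 The discriminant of $K$ has absolute value $f^{D-1}$, so every ideal
class contains an integral ideal of norm at most $f^{D/2}$. The number of
such ideals is at most $f^D\zeta_K(2)$, where $\zeta_K$ is the Dedekind zeta
function. Since $\zeta_K(2)\le(\pi^2/6)^D$, the class number is at most
$(2f)^D$.

Consider the products of $\kappa D$ distinct ideals taken from the
$k\varphi(D)$ primes $\sigma^i\fl_j$ with $0\le i<\varphi(D)$ and
$1\le j\le k$. As $\varphi(D)\ge D/\nu$, their number is
$\binom{k\varphi(D)}{\kappa D}\ge(k/\nu\kappa)^{\kappa D}$. Some ideal class
contains at least $(k/\nu\kappa)^{\kappa D}(2f)^{-D}$ of them. Fix one
product $\fa_0$ in this class. For every product $\fa$ in the class write
$\fa/\fa_0=(\alpha_\fa)$, and put $u_\fa:=\alpha_\fa^\Pi\in U$.

\step3 We claim that the $u_\fa$ are distinct modulo $p$. Let $\fa\ne\fb$ and
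$w:=u_\fa/u_\fb$. We have $\fa/\fb=\prod_j\fl_j^{e_j}$, where the $e_j$ are
polynomials in $\sigma$ of degree less than $\varphi(D)$, not all zero. Hence
$\psi(e_j\Pi)\ne0$ for some $j$. It follows that $(w)=(\fa/\fb)^\Pi$ is not
the unit ideal, and so $w\ne1$.

Write $\Pi=\Pi_+-\Pi_-$, where each of $\Pi_\pm$ is a sum of $\nu/2$ elements
of $\Gamma$, and let $\fc:=\fa^{\Pi_-}\fb^{\Pi_+}$. The ideal $(w-1)\fc$ is
integral and non-zero. All conjugates of $w$ have absolute value $1$, so the
norm of this ideal is at most $2^DY^{\nu\kappa D}<p^D$. It is therefore not
divisible by $p$, and $w\not\equiv1\pmod p$.

Thus $|\overline U|\ge(k/\nu\kappa)^{\kappa D}(2f)^{-D}$, and the theorem
follows from \eqref{e:Uupper}.
\end{proof}

The second theorem says that common divisors of this size are rare.

\begin{theorem}\label{t:upper}
Let $a,b\ge2$ be multiplicatively independent integers, let $\cT$ be a finite
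non-empty set of odd integers greater than $1$, and put
$W:=\sum_{t\in\cT}\varphi(t)$. For each $t\in\cT$ let $\alpha_t$ and
$\beta_t$ be $t$th roots of unity, with $\alpha_t$ primitive. Suppose that
each ideal $\fe_t:=(a-\alpha_t,\,b-\beta_t)$ of $\Z[\alpha_t]$ has norm at
least $e^{\mu t}$, where $e^\mu>8W^2$. Then
  $$ W\le2000\,\mu^{-2}\log a\,\log b. $$
\end{theorem}

\begin{proof}
Write $\Lambda:=\log a\log b$ and $\Delta_t:=N\fe_t$. The \emph{weight} of a
subset of $\cT$ is the sum of $\varphi(t)$ over this subset. For
$F\in\Z[X,Y]$, let $\|F\|$ be the sum of the absolute values of the
coefficients, and let $w(F)$ be the weight of the set of those $t$ for which
$F(\alpha_t,\beta_t)=0$.

\step1 We first establish two implications:
\begin{align}
  F(a,b)\ne0\ &\Longrightarrow\ \mu\,w(F)\le\log|F(a,b)|,\label{e:one}\\
  F(a,b)=0,\ \|F\|<e^\mu\ &\Longrightarrow\ w(F)=W.\label{e:two}
\end{align}
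Since $\alpha_t\equiv a\pmod{\fe_t}$, we have
$\Z[\alpha_t]/\fe_t\cong\Z/\Delta_t\Z$. Thus $F(\alpha_t,\beta_t)=0$ implies
$\Delta_t\mid F(a,b)$; in particular, $\Delta_t\mid\Phi_t(a)$. Recall that if
a prime divides $\Phi_t(a)$, where $t>2$, then either $a$ has order $t$
modulo this prime, or the prime divides $t$ and divides $\Phi_t(a)$ only
once. So the numbers $\Delta_t/\gcd(\Delta_t,t)$ are pairwise coprime. They
are at least $e^{\mu\varphi(t)}$, because $t\le\varphi(t)^2<e^\mu$. This
proves \eqref{e:one}.

Under the assumptions of \eqref{e:two}, the number $F(\alpha_t,\beta_t)$ lies
in $\fe_t$, and its norm is at most $\|F\|^{\varphi(t)}<\Delta_t$ in absolute
value. Hence it is zero.

\step2 For a positive integer $M$, let the \emph{$M$-box} consist of the
monomials $X^iY^j$ with
  $$ 0\le i\le A:=\sqrt{M\log b/\log a},\qquad
     0\le j\le B:=\sqrt{M\log a/\log b}. $$
It contains more than $AB=M$ monomials. Their values at $(a,b)$ are distinct
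and do not exceed $a^Ab^B=\exp(2\sqrt{M\Lambda})$.

Two monomials of the $t$-box agree at $(\alpha_t,\beta_t)$, and $\Delta_t$
divides the difference of their values at $(a,b)$. Consequently
$\mu t\le2\sqrt{t\Lambda}$; that is, $t\le4\Lambda/\mu^2$ for every
$t\in\cT$. We may assume that $W\ge100\Lambda/\mu^2$. Then there is a subset
$\cT_1\subseteq\cT$ whose weight $W_1$ satisfies
  $$ 100\Lambda/\mu^2\le W_1\le200\Lambda/\mu^2. $$
From now on $M:=2W_1$. Note that $W_1\ge2$ and
$2\sqrt{M\Lambda}\le0.3\mu W_1$.

\step3 At most $(2T+1)^{\varphi(t)}$ elements of $\Z[\alpha_t]$ have all
conjugates bounded by $T$ in absolute value: the open polydiscs of radius
$1/2$ about their images in $\C^{\varphi(t)/2}$ are disjoint. Fix $M$
monomials of the $M$-box, and consider their $(2M+1)^{2W_1}$ linear
combinations with integer coefficients in $[0,2M]$. At the points
$(\alpha_t,\beta_t)$, $t\in\cT_1$, these give at most $(4M^2+1)^{W_1}$ tuples
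of values. Subtracting two combinations with the same tuple, we get a
polynomial $F\ne0$ with
  $$ w(F)\ge W_1,\qquad \|F\|\le2M^2<e^\mu. $$
Now $|F(a,b)|\le\exp(\mu+0.3\mu W_1)<\exp(\mu W_1)$. So $F(a,b)=0$ by
\eqref{e:one}, and then $w(F)=W$ by \eqref{e:two}.

\step4 Factor $F=F_0F_1\dotsm F_m$ in $\Z[X,Y]$, where $F_0(a,b)\ne0$ while
$F_1,\dots,F_m$ are irreducible and vanish at $(a,b)$. The Mahler measure of
$F_0$ does not exceed that of $F$, whence
$\|F_0\|\le2^{A+B}\|F\|\le a^Ab^Be^\mu$. Thus \eqref{e:one} gives
$w(F_0)\le1+0.6W_1\le2W_1$.

Let $i\ge1$, and let $F_i$ have degree $A_i$ in $X$ and degree $B_i$ in $Y$.
If $F_i$ divided $F_i(X^2,Y^2)$, then it would vanish at $(a^{2^j},b^{2^j})$
for all $j\ge0$. This is impossible: the monomials take distinct values at
$(a,b)$, so for large $j$ one term dominates the others. Hence $F_i$ and
$F_i(X^2,Y^2)$ are coprime. By B\'ezout's theorem on
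$\mathbb P^1\times\mathbb P^1$, they have at most $4A_iB_i$ common zeros.

If $F_i(\alpha_t,\beta_t)=0$, then $F_i$ vanishes at all $\varphi(t)$
conjugates of this point. As $t$ is odd, squaring permutes these conjugates,
so all of them are common zeros. Therefore $w(F_i)\le4A_iB_i$, and
  $$ W=w(F)\le2W_1+4AB=10W_1\le2000\Lambda/\mu^2. \qedhere $$
\end{proof}

It remains to estimate the cost of a test. We use the standard fact that
integer and polynomial arithmetic, multipoint evaluation, interpolation,
discrete Fourier transforms of any length, and the evaluation of $\exp$ and
$\log$ to a given precision all take quasi-linear time; see
\cite{GG13,BZ10}. The notation $\tO$ hides powers of $\log L$.

\begin{lemma}\label{l:cost}
Let $K\subseteq\Q(\zeta)$ have degree $D$, and let $\ell\equiv1\pmod f$ be a
prime not exceeding $L^9$. The test $(K,\ell)$ can be performed in time
  $$ \tO\big(\ell/f+f\min\{P(f-1),L\}+DL^2\big). $$
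\end{lemma}

\begin{proof}
We compute $J$, then its norm, and then the $n$th power of the norm.

\step1 Keep the notation of Example~\ref{x:jacobi}. One of the numbers $a^m$
with $1\le a\le m+1$ is not $1$ modulo $\ell$, and we take it for $z$.
Following Pollard and Strassen, evaluate the polynomial $(X+1)\dotsm(X+m)$ at
$0,m,\dots,(f-1)m$ modulo $\ell$. This yields all factorials $(bm)!$ with
$b\le f$ modulo $\ell$, and hence the right-hand sides of \eqref{e:binom}.

Write $J=\sum_{i=0}^{f-1}c_i\zeta^i$, where $c_i\in[0,\ell-2]$ is the number
of terms of the Jacobi sum equal to $\zeta^i$. We know $\sum_ic_iz^{bi}$
modulo $\ell$ for $1\le b\le f-1$ from \eqref{e:binom}, and for $b=0$ this
sum is $\ell-2$. Interpolation gives the $c_i$. The time spent is
$\tO(m+f)$.

\step2 Let $d\mid f-1$, and let $K_d$ be the subfield of degree $d$. Fix a
primitive root $g$ modulo $f$. The Gaussian periods
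  $$ \eta_i:=\sum_{0\le j<f-1,\ j\equiv i\ (\mathrm{mod}\ d)}\zeta^{g^j},
     \qquad i\in\Z/d\Z, $$
form an integral basis of $K_d$, which the Galois group shifts cyclically. We
claim that after a precomputation taking time $\tO(f+dB)$, two integers of
$K_d$ with $B$-bit coordinates can be multiplied in time $\tO(dB)$. Here
$B\le L^{O(1)}$.

The conjugates of $\alpha=\sum_ia_i\eta_i$ are
$\alpha_j=\sum_ia_i\eta_{i+j}$. For a character $\rho$ modulo $f$ with
$\rho^d=1$, we have
  $$ \sum_j\rho(g^j)\alpha_j=G(\rho)\sum_i\overline\rho(g^i)a_i,
     \qquad G(\rho):=\sum_{a=1}^{f-1}\rho(a)\zeta^a, $$
and $1\le|G(\rho)|\le\sqrt f$. Given the Gauss sums $G(\rho)$, we can thus
pass from coordinates to conjugates and back by Fourier transforms, losing
$O(\log f)$ bits of precision. We multiply the conjugates, and round the
resulting coordinates to integers. So it suffices to find all the $G(\rho)$
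to $O(B+\log f)$ bits in time $\tO(f+dB)$.

From the definition, compute approximations $G_0(\rho)$ with relative error
at most $1/100$ in time $\tO(f)$. Write $G(\rho)=G_0(\rho)e^{\delta(\rho)}$
with $|\delta(\rho)|\le1/50$. For real $\rho$ the Gauss sum is known exactly.
For the other characters we have $G(\rho)^2=S(\rho)G(\rho^2)$, where
$S(\rho):=\sum_{a=2}^{f-1}\rho(a(1-a))$. All the $S(\rho)$ are given by one
Fourier transform of an integer vector of length $d$, and this vector is
found in time $\tO(f)$. With the principal branch of the logarithm,
  $$ 2\delta(\rho)-\delta(\rho^2)=c(\rho)
       :=\log\big(S(\rho)G_0(\rho^2)/G_0(\rho)^2\big). $$
If $\rho\ne1$ lies on a cycle of length $r$ of the squaring map, then
  $$ \delta(\rho)=(1-2^{-r})^{-1}\sum_{i=0}^{r-1}2^{-i-1}c(\rho^{2^i}). $$
We use this once for each cycle, and find the remaining values from
$\delta(\rho)=(c(\rho)+\delta(\rho^2))/2$. This takes $O(d)$ numerically
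stable operations, and the claim follows.

\step3 Descend from $\Q(\zeta)$ to $K$ through $O(\log f)$ extensions
$K_d/K_{d/q}$ of prime degree $q\le P(f-1)$, taking the relative norm at each
stage. If $\tau$ generates the Galois group of such an extension and
$N_j:=\prod_{i<j}\tau^i\alpha$, then $N_{2j}=N_j\cdot\tau^jN_j$ and
$N_{j+1}=\alpha\cdot\tau N_j$. So the norm $N_q$ takes $O(\log q)$
multiplications in $K_d$.

The numbers occurring at this stage have conjugates bounded by
$\ell^{qf/d}$, and hence coordinates of $\tO(qf/d)$ bits. We replace each
coordinate by its absolutely least residue modulo $n$ as we go. By Step 2,
the stage takes time $\tO(f+d\min\{qf/d,L\})=\tO(f\min\{q,L\})$.

We now know $\gamma_\ell$ modulo $n$. Checking \eqref{e:test} takes $O(L)$
multiplications with $L$-bit coordinates, and so time $\tO(f+DL^2)$.
\end{proof}

\section{Proof of the Main Theorem: large prime divisors}\label{s:large}

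It is enough to obtain the exponents $3.3+O(\eps)$ and $3+O(\eps)$ with
absolute implied constants, where $\eps$ is small and $1/\eps$ is a multiple
of $5$. We assume that $n$ is large in terms of $\eps$; smaller integers are
treated by trial division.

\step1 A \emph{block} consists of an admissible prime $f$, a divisor $t>1$ of
$t(f)$, and $k$ distinct primes $\ell\equiv1\pmod f$ not exceeding $L^9$. Its
field is the subfield $K\subseteq\Q(\zeta)$ of degree $D:=2^vt$, where $2^v$
is the largest power of $2$ dividing $f-1$. A \emph{$(V,k)$-system} is a
family of blocks, each with $k$ primes $\ell$, whose numbers $t$ are distinct
and have sum at least $V$. We say that $n$ passes the system if it passes all
the tests $(K,\ell)$ of all its blocks.

Suppose that $n$ passes a $(V,k)$-system with $k\ge L^{2\eps}$. Let $p$ be a
prime divisor of $n$ such that $n$ is not a power of $p$ and
$H:=\log p\ge(\log L)^{1.9}$. We show that then
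\begin{equation}\label{e:crit}
  V\,\big(\min\{H,\,kL^{-\eps}\}\big)^2<HL^{1+\eps}.
\end{equation}

Denote the minimum by $h$, so that $h\ge(\log L)^{1.9}$, and put
  $$ \kappa:=\Big\lfloor\frac h{10(\log L)^{1.8}}\Big\rfloor,\qquad
     \mu:=\frac\eps2\,\kappa\log L. $$
Then $\kappa\to\infty$ as $n\to\infty$, and $\mu\ge h/\log L$. Consider a
block, and let $\psi$ be a character of order $D$ modulo $f$. It is odd
because $(f-1)/D$ is odd. Admissibility gives
$\nu=2^{\omega(D)}\le(\log L)^{0.8}$, whence $k/(\nu\kappa)\ge L^\eps$ and
$2L^{9\nu\kappa}\le2e^{0.9H}<p$. Theorem~\ref{t:lower} with $Y=L^9$ yields
  $$ (N\fd)^{1/D}\ge L^{\eps\kappa}/(2L^6)\ge e^\mu. $$

Let $s$ be the largest power of $2$ not exceeding $(\log L)^4$, and set
  $$ a:=n^s,\quad b:=p^s,\quad
     \alpha_t:=\psi(n)^s,\quad\beta_t:=\psi(p)^s. $$
Both $\alpha_t$ and $\beta_t$ are $t$th roots of unity. The former is
primitive, since $n$ is not an $r$th power modulo $f$ for any prime
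$r\mid t$. The ideal $\fe_t=(a-\alpha_t,b-\beta_t)$ of $\Z[\alpha_t]$ is
contained in $\fd$. Hence $(N\fe_t)^{\varphi(D)/\varphi(t)}\ge N\fd$, and as
$\varphi(D)/\varphi(t)\le D/t$, we get $N\fe_t\ge e^{\mu t}$.

The sum $W$ of the numbers $\varphi(t)$ over the system satisfies
$V/\log L\le W\le L^6$. In particular $e^\mu>8W^2$, and
Theorem~\ref{t:upper} gives
  $$ V/\log L\le2000\,s^2LH/\mu^2\le2000(\log L)^{10}LH/h^2. $$
This proves \eqref{e:crit}.

\step2 We describe the algorithms. Put $V_0:=L^{3/5}$ in case (i) and
$V_0:=L^\eps$ in case (ii). Let $V$ run over the \emph{scales}
$V_0,\,V_0L^\eps,\,V_0L^{2\eps},\dots,L^{1+\eps}$, and define
  $$ k_V:=\begin{cases}
       \lceil L^{1+3\eps}/\sqrt V\,\rceil&\text{if $V=V_0$},\\
       \lceil L^{1+3\eps}/V\rceil&\text{if $V>V_0$}.
     \end{cases} $$
The number of scales depends only on $\eps$, and $k_V\ge L^{2\eps}$.
\begin{itemize}
\item[(a)] If $n$ is even, or a perfect power, or not a strong probable prime
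  to some base $2\le a\le L$, declare $n$ composite.
\item[(b)] For each scale $V$, search for a $(V,k_V)$-system as in Step 3
  below. If a search fails, decide the matter by the test of \cite{AKS04}.
\item[(c)] Declare $n$ prime if it passes all the systems, and composite
  otherwise.
\end{itemize}

A large prime is clearly declared prime. Suppose that a composite $n$ is
declared prime in (c). By (a) and Lemma~\ref{l:small}, it has a prime divisor
$p$ to which \eqref{e:crit} applies. Let $V$ be the smallest scale with
$V\ge L^{1+\eps}/H$. Then $VH^2\ge HL^{1+\eps}$. If $V>V_0$, then
$V<L^{1+2\eps}/H$, and so $k_VL^{-\eps}>H$. If $V=V_0$, then
$V(k_VL^{-\eps})^2\ge L^{2+4\eps}\ge HL^{1+\eps}$. In either case
\eqref{e:crit} is violated. Thus both algorithms are correct, and
Theorems~\ref{t:fried}--\ref{t:PD} have not been used so far.

\step3 Fix a scale $V$, and write $V':=VL^\eps$ and $k:=k_V$. Put
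$x:=VL^{1+2\eps}$ in case (i) and $x:=L^{1+4\eps}$ in case (ii). Call a prime
$f\in(x/\log x,x]$ \emph{good} if it is admissible and $t(f)$ has a divisor
in $[\sqrt{V'},V']$. In case (i) we also require that $P(f-1)\le x^{1/3}$.

The search goes through the good primes in increasing order. If $t(f)$ has a
divisor $t\in[\sqrt{V'},V']$ which does not yet belong to a block, we test
for primality all integers $\ell\equiv1\pmod f$ up to $y:=x^{12/5+\eps}$.
If at least $k$ of them are prime, we form a block. We stop as soon as the
sum of the numbers $t$ reaches $V$. At most $2\sqrt V$ blocks are formed, and
the sum of their numbers $t$ is at most $2V'$.

We claim that there are $\gg x/\log x$ good primes. In case (i), by
Theorem~\ref{t:fried} and Lemma~\ref{l:adm}, there are that many admissible
primes $f\in(x/\log x,x]$ with
  $$ P(f-1)\le x^{1/3}\le V'\quad\text{and}\quad t(f)\ge\sqrt{V'}. $$
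Each of them is good. Indeed, if $t(f)$ has a prime factor which is at least
$\sqrt{V'}$, we take this factor. Otherwise we multiply the prime factors of
$t(f)$ until the product first reaches $\sqrt{V'}$.

In case (ii), write $V'=x^c$; here $c\in(0,1)$ is one of finitely many
numbers determined by $\eps$. The integer $r:=\lfloor1/c\rfloor+1$ satisfies
$c/2<1/r<c$. Fix $0<\eta<\min\{1/r-c/2,\,\eps/(2r)\}$. By
Corollary~\ref{c:PD} and Lemma~\ref{l:adm}, there are $\gg x/\log x$
admissible primes $f\in(x/\log x,x]$ with $t(f)>L^\eps$ and
  $$ f-1=m\,q_1\dotsm q_r,\qquad m\le x^{r\eta}\le L^\eps, $$
where the $q_i$ are primes in $[\sqrt{V'},V']$. Since $t(f)$ divides $f-1$
and exceeds $m$, it is divisible by some $q_i$. So $f$ is good, and the claim
is proved.

We have $y\le L^9$ and $\pi(y)/(2x)\ge x^{7/5}\ge k$. By
Theorem~\ref{t:AGP}, the hunt for $k$ primes $\ell$ fails for only $O(1)$
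values of $f$. Suppose that the search ends with $\sum t<V$. Then every other
good prime is congruent to $1$ modulo the number $t$ of some block. As
$t^2\ge V'$, the number of good primes is at most
  $$ O(1)+\sum\frac xt\le O(1)+\frac x{V'}\sum t\le O(1)+xL^{-\eps}, $$
a contradiction. So for large $n$ all the searches succeed.

\step4 We estimate the running time, suppressing factors $L^{O(\eps)}$.

Part (a) takes time $L^3$. For a given scale, we factor all integers up to
$x$ by a sieve, and reduce $n$ modulo each prime $f\le x$. This identifies
the good primes in time $xL$, which is at most $L^3$. The hunt for primes
$\ell$ is carried out $O(\sqrt V)$ times. By \cite{AKS04}, each candidate is
tested in time $(\log L)^{O(1)}$, so each hunt takes time $x^{7/5}$.

A system consists of at most $2k\sqrt V$ tests, and the degrees of its fields
add up to at most $2V'(\log L)^4$. The term $DL^2$ of Lemma~\ref{l:cost}
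therefore contributes $kVL^2$. This is at most $\sqrt{V_0}\,L^3$, which is
$L^{3.3}$ in case (i) and $L^3$ in case (ii).

In case (ii) we have $x=L^{1+4\eps}$. The remaining terms of
Lemma~\ref{l:cost}, together with the hunts, contribute
$k\sqrt V\,(x^{7/5}+xL)$. This is at most $L^3$, since $k\sqrt V$ is at most
$L$.

In case (i) we have $fP(f-1)\le x^{4/3}$. The remaining terms and the hunts
thus contribute $k\sqrt V\,(VL)^{7/5}$. For $V>V_0$ this is
$L^{12/5}V^{9/10}$, which is at most $L^{3.3}$. For $V=V_0$ it is
$L\cdot L^{56/25}=L^{3.24}$.

The total time is therefore $L^{3.3+O(\eps)}$ in case (i) and $L^{3+O(\eps)}$
in case (ii), and the Main Theorem is proved. \qed

\bigskip

\end{document}
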